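# Smooth fit and optimal reflection for convex singular control in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1989 Soner and Shreve solved the convex singular control problem for planar Brownian motion. They showed that the value function is $C^2$, that the free boundary is regular, and that the optimal process is an obliquely reflected Brownian motion. They left higher dimensions open. We prove these statements in every dimension. We allow any nondegenerate diffusion with affine coefficients, any smooth convex gradient constraint, and finitely many Markov regimes. The value function is locally $C^{2,1}$, and it is never $C^3$ across the free boundary. The free boundary has no singular points and is transversal to the direction of control. The unique optimal control is a Skorokhod reflection that jumps only at time zero and at changes of regime.

## 1. Introduction

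Ferrari and Yang [FY] solve an extraction problem with one price and two regimes by explicit computation. For a strictly convex running cost they find that the value function is a classical solution of the HJB system ("smooth fit"). The optimal policy reflects the state at a free boundary and jumps at regime changes. Whether this structure persists in several dimensions, where nothing is explicit, is a basic question of singular control; see [DF, §1.1] and [FFRR, §5].

### Previous results

The model problem is

$$\max\{u-\Delta u-h,\ |Du|^2-1\}=0\quad\text{in }\mathbb R^n,\qquad h\text{ strongly convex}.$$

* For $n=2$, Soner and Shreve [SS1] proved that $u$ and the free boundary are $C^{2,\alpha}$, and constructed the optimal reflected process. They wrote that their argument "depends heavily on the fact that only two dimensions are involved", and that "we have not found a way to obtain a similar result in higher dimensions".
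* For $n\ge3$, the known regularity is $C^{1,1}$ [E, Wi, Hy], except for radial data (see [Hy, Theorem 1.3]). Kruk [Kr] bypassed boundary regularity by characterizing the optimal control through a *modified* Skorokhod problem, which allows jumps along segments of the free boundary. Dianetti and Ferrari [DF] obtained such a characterization for diffusions controlled in one direction, under monotonicity conditions.
* More is known when the active constraint is linear in $Du$, since one partial derivative then solves an obstacle problem. See [SS2, WCM] and the recent work of Chen and Qian [CQ], which treats box constraints away from corners, and also corners when $n=2$.

To my knowledge, smooth fit and regularity of the whole free boundary have remained open for the model problem in every dimension $n\geq 3$.

### Results

Let $\mu(x)$ be an affine vector field on $\mathbb R^n$, and let $\sigma(x)$ be an affine matrix field with columns $\sigma_k$. Assume that $a=\frac12\sigma\sigma^T$ is positive definite at every point. For $\rho\ge0$ put

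$$L_0=a:D^2+\mu\cdot D,\qquad L=L_0-\rho .$$

Let $H\in C^\infty(\mathbb R^n)$ be convex with $H(0)<0$, and put $K=\{H\le0\}$. Balls, smooth convex bodies, cylinders, slabs and half-spaces are all allowed.

**Theorem 1.** *Let $h\in C^{1,1}_{\rm loc}(\mathbb R^n)$ satisfy $D^2h\ge c_0I$ with $c_0>0$. Let $u\in C^{1,1}_{\rm loc}(\mathbb R^n)$ be a convex solution of*

$$\max\{-Lu-h,\ H(Du)\}=0\quad\text{a.e.}\tag{1.1}$$

*Assume that $\Omega=\{H(Du)<0\}$ is nonempty, and put $b=DH(Du)$.*

**(a)** *$u\in C^2(\mathbb R^n)$. Every $x\notin\Omega$ is uniquely of the form $z+tb(z)$ with $z\in\partial\Omega$ and $t\ge0$, and $Du$ is constant on each such ray. The map $\pi(x)=z$, extended by the identity on $\Omega$, is continuous.*

**(b)** *If $h\in C^2$, then $\Omega$ has $C^1$ boundary and $b\cdot\nu>0$ on $\partial\Omega$, where $\nu$ is the outer normal. Moreover $u\in C^{2,1}_{\rm loc}(\mathbb R^n)$, and $u$ is not $C^3$ near any point of $\partial\Omega$.*

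**(c)** *If $h\in C^{k,\alpha}_{\rm loc}$ with $k\ge2$ and $0<\alpha<1$, then $\partial\Omega$ is locally $C^{k,\alpha}$ and $u\in C^{k+2,\alpha}_{\rm loc}(\overline\Omega)$. In particular, $\partial\Omega$ is $C^\infty$ if $h$ is.*

For the control problem, let $Y$ be a finite-state Markov chain with generator $(\lambda_{ij})$, independent of a Brownian motion $W$. Each regime $i$ has coefficients $\mu_i,\sigma_i$ as above, with operator $L_i$. A control is an adapted càdlàg process $\xi$ of locally finite variation with $\xi_{0-}=0$. The state satisfies

$$dX_t=\mu_{Y_t}(X_t)\,dt+\sigma_{Y_t}(X_t)\,dW_t-d\xi_t,\qquad X_{0-}=x,\quad Y_0=i.$$

Put $\kappa(v)=\sup_{p\in K}p\cdot v\in[0,\infty]$ and $\kappa(d\xi)=\kappa(d\xi/d|\xi|)\,d|\xi|$. Define

$$J_i(x,\xi)=\mathbb E\int_{[0,\infty)}e^{-\rho t}\big(h_{Y_t}(X_t)\,dt+\kappa(d\xi_t)\big),\qquad V_i(x)=\inf_\xi J_i(x,\xi).$$

**Theorem 2.** *Let $\rho>0$, and let $0\le h_i\in C^{2,\alpha}_{\rm loc}$ satisfy $c_0I\le D^2h_i\le C_0I$. Assume that the uncontrolled state satisfies $\mathbb E\int_0^\infty e^{-\rho t}|X_t|^2dt<\infty$ from every $(x,i)$. (This is automatic for constant coefficients.) Then:*

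**(i)** *The functions $V_i$ belong to $C^{2,1}_{\rm loc}(\mathbb R^n)$ and solve, classically,*

$$\max\Big\{-L_iV_i-\sum_j\lambda_{ij}V_j-h_i,\ H(DV_i)\Big\}=0.\tag{1.2}$$

**(ii)** *Each $\Omega_i=\{H(DV_i)<0\}$ has locally $C^{2,\alpha}$ boundary, on which $b_i=DH(DV_i)$ points strictly outward.*

**(iii)** *There is a unique optimal control. At time $0$ and at each jump of $Y$, it moves the state to $\pi_{Y_t}(X_{t-})$, with $\pi_i$ as in Theorem 1(a). Between these times $X$ is continuous, stays in $\overline\Omega_{Y_t}$, and $d\xi_t=b_{Y_t}(X_t)\,d\Lambda_t$. Here $\Lambda$ is continuous, nondecreasing, and increases only when $X_t\in\partial\Omega_{Y_t}$.*

Since $\rho=0$ is allowed, Theorem 1 also applies to ergodic control.

**Corollary 3.** *Let $f\in C^\infty(\mathbb R^n)$ be strongly convex. Let $(\lambda^*,u^*)$ be Hynd's eigenvalue and convex solution for $\max\{\lambda-\Delta u-f,|Du|-1\}=0$. Then $u^*\in C^{2,1}_{\rm loc}$, its free boundary is $C^\infty$, and*

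$$\lambda^*=\inf\Big\{\sup_{|D\psi|<1}(\Delta\psi+f):\ \psi\in C^2(\mathbb R^n),\ \liminf_{|x|\to\infty}\psi(x)/|x|\ge1\Big\}.$$

*Proof.* By [Hy, Theorem 1.1], $u^*$ is convex, $C^{1,1}$, and asymptotic to $|x|$. It therefore has a critical point, and Theorem 1 applies with $h=f-\lambda^*$. The formula is proved in [Hy, Theorem 1.4] on the condition that a $C^2$ supersolution with this growth exists. ∎

Degenerate noise and constraint sets with corners are not treated. In particular, the model of [FY], whose reserve carries no noise, is not itself a special case.

### The method

Following [SS1], we use the flow of $b$ and an obstacle problem for $w=-H(Du)$. The right-hand side $F$ of that problem is quadratic in $D^2u$. In the plane, the Hessian on the free boundary has rank at most one, so the equation determines it. In higher dimensions $F$ is a priori only bounded and could vanish, so the regularity theory of the obstacle problem does not apply.

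We overcome this in three steps.

1. The defect $Lu+h$ is at most $\ell F$, where $\ell$ measures the distance back to the tip of the control ray. Near a tip, this makes the oscillation of $F$ small *relative to $F$ itself*.
2. A blow-up argument then shows that $w^{3/4}$ is a lower barrier for $D^2u$. This gives smooth fit without knowing that $F>0$, which is what allows us to handle coupled regimes.
3. The defect is also at most $CF^2$. At a zero of $F$ this yields a third-order expansion that contradicts Hopf's lemma.

## 2. Notation and standard facts

Constants $c,C>0$ may depend on the data, on $u$, and on the compact set under consideration. Fix $q=2n$. Write $(f)_{x,r}$ for the mean of $f$ on $B_r(x)$, and put $\|f\|_{x,r}=((|f|^q)_{x,r})^{1/q}$.

We use the Harnack inequality with right-hand side in $L^q$, and the $W^{2,q}$ and Schauder estimates, from [GT]. We also use the following results.

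**(F1) Pointwise estimates** [CZ]. Let $a_0$ be a constant positive definite matrix, let $1<s<\infty$, and let $\gamma>0$ be a non-integer. Suppose $v\in W^{2,s}$ near $0$, and $a_0:D^2v$ differs from a polynomial by $O(r^\gamma)$ in $L^s$-mean on $B_r$. Then there is a polynomial $P$ of degree less than $\gamma+2$ such that $D^j(v-P)=O(r^{\gamma+2-j})$ in $L^s$-mean on $B_r$, for $j=0,1,2$.

**(F2) Bony's maximum principle** [Bo]. Let $\mathcal A$ be a possibly degenerate elliptic operator on $\mathbb R^N$, with locally bounded coefficients and no zero-order term. If $Z\in W^{2,s}$, $s>N$, has a local minimum at a point, then $\mathcal AZ\le-c<0$ cannot hold a.e. near that point.

**(F3) Entire solutions** [Ca]. Every nonnegative solution of $\Delta U=\mathbf 1_{\{U>0\}}$ in $\mathbb R^n$ is convex. (If $U$ has no zero, it is a quadratic polynomial by Liouville's theorem.)

**(F4) Regular points** [Ca, FGS]. Let $w\ge0$ solve $\operatorname{div}(aDw)=f\mathbf 1_{\{w>0\}}$, with $a$ Lipschitz and elliptic and $f$ positive and Hölder continuous. At a free boundary point, either the quadratic blow-ups of $w$ are nonzero polynomials, or the free boundary is a $C^{1,\beta}$ hypersurface nearby for some $\beta>0$.

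**(F5) Higher regularity** [KN]. Suppose that, near a boundary point, $\partial\Omega$ is $C^1$, $w\in C^2(\overline\Omega)$, $L_0w=F$ in $\Omega$, and $w=|Dw|=0$ on $\partial\Omega$. If $F>0$ and $F\in C^{j,\beta}$, with $j\ge1$ and $0<\beta<1$, then $\partial\Omega$ is $C^{j+1,\beta}$ there.

In Sections 3–7, $u$ is as in Theorem 1. Put

$$E=\mathbb R^n\setminus\Omega,\quad A=D^2u,\quad Q=D^2H(Du),\quad w=-H(Du),\quad g=Lu+h.$$

Then $A,Q,w,g\ge0$, $\Omega=\{w>0\}$, $g=0$ in $\Omega$, and $Dw=-Ab$ a.e. Interior regularity gives $u\in W^{4,s}_{\rm loc}(\Omega)$ for all $s<\infty$.

Define

$$\mathcal F(x,p,A)=DH(p)\cdot\Big(D_x\big[a(x):A+\mu(x)\cdot p+h(x)\big]-\rho p\Big)-a(x):\big(A\,D^2H(p)A\big),$$

and put $F(x)=\mathcal F(x,Du(x),A(x))$. The function $\mathcal F$ is locally Lipschitz, and it is $C^1$ if $h\in C^2$. We have

$$L_0w+b\cdot Dg=F\quad\text{in distributions},\tag{2.1}$$

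where $b\cdot Dg$ means $\operatorname{div}(bg)-g\operatorname{div}b$.

For smooth $u$, (2.1) follows by differentiating the definitions of $w$ and $g$. In general, mollify $u$. The corresponding $w$ and $b$ converge locally uniformly, while $g$, $\operatorname{div}b$ and $F$ converge a.e. with local uniform bounds.

## 3. Rays and the obstacle problem

Let $\Phi_t$ be the local flow of the locally Lipschitz field $b$.

Take $x\in E$ and put $p=Du(x)$. Then $b=b(x)$ is a nonzero outer normal to $K$ at $p$. For $t\ge0$, convexity gives $u(x+tb)\ge u(x)+tp\cdot b$, and the constraint $Du\in K$ gives the reverse inequality. So $p$ is a subgradient at $x+tb$, and

$$Du(x+tb(x))=Du(x),\qquad \Phi_tx=x+tb(x)\qquad(x\in E,\ t\ge0).\tag{3.1}$$

Thus $E$ is forward invariant and $\Omega$ is backward invariant.

Put $\ell=0$ on $\Omega$, and

$$\ell(x)=\sup\{t\ge0:Du(x-tb(x))=Du(x)\}\qquad(x\in E).$$

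The level sets of $Du$ are closed and convex, so these $t$ form a closed interval. It follows that $\ell$ is upper semicontinuous.

Also $\ell$ is finite. Otherwise $u$ would be affine on the line $x+\mathbb Rb$. The supporting plane at any point $y$ would then satisfy $Du(y)\cdot b=p\cdot b$, which is impossible for $y\in\Omega$. Hence $\ell$ is locally bounded.

Call $z\in E$ a **tip** if $\ell(z)=0$. Put $\pi(x)=x-\ell(x)b(x)$, which is a tip when $x\in E$. By (3.1), $\Phi_{-t}x\in\Omega$ for $t>\ell(x)$, as long as the flow exists. So all tips lie on $\partial\Omega$. Each trajectory contains at most one tip, and the flow maps are locally bi-Lipschitz. By Fubini's theorem, the tips form a null set.

**Lemma 4.** *Let $x\in\mathbb R^n$, $p\in\partial K$, $b=DH(p)$, $Q=D^2H(p)$, and let $A_0\ge0$ be symmetric. For $t\ge0$ put $A_t=A_0(I+tQA_0)^{-1}$ and*

$$G(t)=a(x+tb):A_t+\mu(x+tb)\cdot p+h(x+tb)-\rho t\,b\cdot p.$$

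*Then $G'(t)=\mathcal F(x+tb,p,A_t)$, and $G''\ge c_0|b|^2$ a.e.*

*Proof.* We have $A_t=A_0^{1/2}(I+tA_0^{1/2}QA_0^{1/2})^{-1}A_0^{1/2}\ge0$ and $A_t'=-A_tQA_t$. This gives the formula for $G'$. Since $\mu$ and $\sigma_k$ are affine, a second differentiation gives

$$G''=D^2h(b,b)+\sum_kA_t(\eta_k,\eta_k),\qquad \eta_k=(D\sigma_k)b-QA_t\sigma_k(x+tb).\qquad∎$$

**Proposition 5.** *We have $w\in W^{2,s}_{\rm loc}(\mathbb R^n)$ for all $s<\infty$. Almost everywhere,*

$$L_0w=F\mathbf 1_\Omega\le F,\tag{3.2}$$

$$0\le g\le\ell|F|,\qquad g\le CF^2.\tag{3.3}$$

*Proof.* Call $y\in E$ good if it is a density point of $E$, $Du$ is differentiable at $y$, and $g(y)\ge0$. By Fubini's theorem, almost every $x\in E$ is good, has $\ell(x)>0$, and is such that $x-sb(x)$ is good for a.e. $s\in(0,\ell(x))$. Fix such an $x$ and write $b=b(x)$.

If $y$ and $y+tb$ are good points of this ray, with $t>0$, differentiating (3.1) at the density point $y$ gives

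$$A(y+tb)(I+tQA(y))=A(y).$$

By Lemma 4, for a.e. $s\in(0,\ell(x))$,

$$g(x)-g(x-sb)=\int_0^sF(x-\tau b)\,d\tau,\qquad F(x-sb)\le F(x)-c_0|b|^2s.\tag{3.4}$$

It follows that, for each $t>0$ and a.e. $x$ at which $\Phi_{-t}$ is defined,

$$g(x)-g(\Phi_{-t}x)\ge\int_0^t(F\mathbf 1_E)(\Phi_{-s}x)\,ds.\tag{3.5}$$

Indeed, both sides vanish if $x\in\Omega$, and equality holds if $t\le\ell(x)$. If $x\in E$ and $t>\ell(x)$, then $g(\Phi_{-t}x)=0$, and we let $s\uparrow\ell(x)$ in (3.4), using $g\ge0$.

Divide (3.5) by $t$, integrate against a nonnegative test function, change variables, and let $t\downarrow0$. This gives $b\cdot Dg\ge F\mathbf 1_E$. By (2.1), $L_0w\le F\mathbf 1_\Omega$.

For the reverse inequality, let $\chi_\delta$ be smooth and convex, with $\chi_\delta=0$ on $(-\infty,\delta]$ and $\chi_\delta'=1$ on $[2\delta,\infty)$. Since $L_0w=F$ classically in $\Omega$, we have $L_0\chi_\delta(w)\ge\chi_\delta'(w)F$ in $\mathbb R^n$. Letting $\delta\to0$ gives $L_0w\ge F\mathbf 1_\Omega$.

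Therefore $L_0w=F\mathbf 1_\Omega$, so $w\in W^{2,s}_{\rm loc}$ and $b\cdot Dg=F\mathbf 1_E$. By the commutator lemma [DL, Lemma II.1], the mollifications $g_\delta$ satisfy $b\cdot Dg_\delta\to F\mathbf 1_E$ in $L^1_{\rm loc}$. Integrating along the flow shows that (3.5) is an equality a.e.

Take a rational $t$ slightly larger than $\ell(x)$. Using (3.4), we obtain for a.e. $x\in E$

$$0\le g(x)=\int_0^{\ell(x)}F(x-sb)\,ds\le\ell(x)F(x)-\tfrac12c_0|b|^2\ell(x)^2.$$

Thus $F\ge c\ell>0$ a.e. on $E$, locally, and (3.2) and (3.3) follow. ∎

In particular $w\in C^1(\mathbb R^n)$, and $Dw=0$ on $E$.

## 4. A gradient inequality near a tip

Fix a tip $z$. All balls in this section lie in a fixed bounded neighbourhood of $z$ and have radius at most $1$. Put

$$\omega(x,r)=\|A-(A)_{x,r}\|_{x,r}+r,\qquad N(x,r)=\|F\|_{x,r}.$$

Since $\mathcal F$ and $Du$ are locally Lipschitz, for $R\geq1$ we have

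$$\|F-(F)_{x,r}\|_{x,r}\le C\omega(x,r),\qquad N(x,Rr)\le N(x,r)+C_R\,\omega(x,Rr).\tag{4.1}$$

There is a fixed $\theta\in(0,\frac12)$ such that

$$\omega(x,\theta r)\le\tfrac14\theta^{2/3}\omega(x,r)+C\|g\|_{x,r}+Cr.\tag{4.2}$$

To see this, write $a(x):A=\text{const}+f$ on $B_r(x)$, where $|f|\le g+Cr$. Solve $a(x):D^2v=f$ in this ball with zero boundary values, so that $\|D^2v\|_{x,r}\le C\|f\|_{x,r}$. The entries of $A-D^2v$ solve the homogeneous constant-coefficient equation. Their oscillation on $B_{\theta r}(x)$ is therefore at most $C\theta(\omega(x,r)+\|f\|_{x,r})$. Choosing $\theta$ with $C\theta\le\frac14\theta^{2/3}$ gives (4.2).

Suppose that $g(y)\le\Gamma|y-x|^{1/2}$ a.e. on $B_r(x)$. Iterating (4.2) shows that the means $(A)_{x,s}$ converge as $s\to0$. Calling the limit $A(x)$, we get

$$\|A-A(x)\|_{x,s}\le C(s/r)^{1/2}\big(\omega(x,r)+\Gamma r^{1/2}\big)\qquad(0<s\le r).\tag{4.3}$$

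**Lemma 6.** *For every $\varepsilon>0$ there are $r_0,M>0$ such that*

$$\omega(x,r)\le\varepsilon N(x,r)+Mr^{2/3}\qquad(|x-z|\le r_0,\ 0<r\le r_0).$$

*Proof.* Suppress $x$. By (4.1), $N(r)\le N(\theta r)+C_1\omega(r)$. We may assume $C_1\varepsilon\le\frac13$.

Given $\eta>0$, upper semicontinuity provides $r_0$ such that $\ell\le\eta$ on $B_{2r_0}(z)$. Then $\|g\|_{x,r}\le\eta N(r)$ by (3.3). For small enough $\eta$, (4.2) yields

$$\omega(\theta r)\le\tfrac13\theta^{2/3}\omega(r)+\tfrac\varepsilon2N(\theta r)+Cr.$$

Since $A$ is bounded, the claim holds for $r\in[\theta r_0,r_0]$ if $M$ is large. If it holds at $r$, then $\omega(r)\le\frac32(\varepsilon N(\theta r)+Mr^{2/3})$. Hence

$$\omega(\theta r)\le\varepsilon N(\theta r)+\tfrac M2(\theta r)^{2/3}+Cr.$$

This gives the claim at $\theta r$ once $M\ge2C\theta^{-2/3}$. ∎

The next estimate is the main step. It requires no positive lower bound on $F$.

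**Proposition 7.** *In $\Omega$, near the tip $z$,*

$$a\,Dw\cdot Dw\le3Fw+Cw^{5/4}.\tag{4.4}$$

*Proof.* Otherwise there are points $x_k\in\Omega$ with $x_k\to z$ at which

$$a\,Dw\cdot Dw>3Fw+kw^{5/4}.\tag{4.5}$$

*Rescaling.* By continuity in $r$, choose $r_k>0$ such that

$$w(x_k)=r_k^2s_k,\qquad s_k:=N(x_k,r_k)+r_k^{2/3}.$$

Then $r_k\le w(x_k)^{3/8}\to0$. Put

$$U_k(y)=\frac{w(x_k+r_ky)}{w(x_k)},\qquad F_k(y)=\frac{F(x_k+r_ky)}{s_k}.$$

We have $U_k\ge0$, $U_k(0)=1$ and $\|F_k\|_{0,1}\le1$. By (3.2),

$$a(x_k+r_ky):D^2U_k+r_k\mu(x_k+r_ky)\cdot DU_k=F_k\mathbf 1_{\{U_k>0\}}\le F_k.\tag{4.6}$$

The Harnack and $W^{2,q}$ estimates bound $U_k$ in $C^1(B_{1/4})$. So $U_k>0$ on a fixed ball $B_\delta$, and $g=0$ on $B_{\delta r_k}(x_k)$. Applying (4.3) with $\Gamma=0$ gives

$$\|F_k-F_k(0)\|_{0,\delta}\le C\omega(x_k,r_k)/s_k.\tag{4.7}$$

The right side is bounded, by Lemma 6. Hence $F_k(0)$ is bounded.

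Dividing (4.5) by $w(x_k)s_k$ gives

$$a(x_k)DU_k(0)\cdot DU_k(0)>3F_k(0)+k\big(r_k^{2/3}/s_k\big)^{3/4}.\tag{4.8}$$

Therefore $r_k^{2/3}/s_k\to0$, and consequently $\|F_k\|_{0,1}\to1$.

*The right-hand sides become constant.* Fix $R\ge1$ and $\varepsilon\le1/(2C_R)$. For large $k$, Lemma 6 and (4.1) give

$$\omega(x_k,Rr_k)\le2\varepsilon s_k+2M(Rr_k)^{2/3}.$$

As $\varepsilon$ is arbitrarily small, $\omega(x_k,Rr_k)/s_k\to0$. Along a subsequence, $F_k$ thus converges in $L^q_{\rm loc}(\mathbb R^n)$ to a constant $f$ with $|f|=1$. By (4.7), also $F_k(0)\to f$.

*The limit.* Apply the Harnack and $W^{2,q}$ estimates on every ball. Along a further subsequence, $U_k\to U$ in $C^1_{\rm loc}$ and weakly in $W^{2,q}_{\rm loc}$. Choose linear coordinates in which $a(z)=I$. Then $U\ge0$, $U(0)=1$, and $\Delta U\le f$ in $\mathbb R^n$, with equality where $U>0$.

If $f=-1$, comparison gives $U(0)\ge R^2/(2n)$ for every $R$, which is absurd. So $f=1$ and $\Delta U=\mathbf 1_{\{U>0\}}$. By (F3), $0\le D^2U\le I$. Hence

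$$0\le U(-DU(0))\le1-\tfrac12|DU(0)|^2.$$

But (4.8) gives $|DU(0)|^2\ge3$, a contradiction. ∎

From (4.4) we read off, in $\Omega$ near $z$,

$$|Dw|\le Cw^{1/2},\qquad F\ge-Cw^{1/4}.\tag{4.9}$$

In particular $\sqrt w$ is Lipschitz near $z$. Furthermore,

$$a:D^2(w^{3/4})=\tfrac34w^{-1/4}(F-\mu\cdot Dw)-\tfrac3{16}w^{-5/4}aDw\cdot Dw\ \ge\ \tfrac3{16}Fw^{-1/4}-C.\tag{4.10}$$

By (4.9), the last expression is bounded below.

## 5. Smooth fit

**Lemma 8.** *Let $O$ be the intersection of $\Omega$ with a ball. Let $\psi\in C(\overline O)$ belong to $W^{2,s}_{\rm loc}(O)$ for all $s<\infty$. Suppose that $\psi\le0$ on $\partial O$, and that $|D\psi|\le C$ and $a:D^2\psi\ge-C$ a.e. in $O$. Then $A\ge\varepsilon\psi I$ in $O$ for some $\varepsilon>0$.*

*Proof.* On $O\times\mathbb R^n$, consider the joint generator of the diffusion and its derivative flow:

$$\mathcal A=\tfrac12\sum_k\big(\sigma_k(x),(D\sigma_k)y\big)^{\otimes2}:D^2_{x,y}+\mu\cdot D_x+(D\mu)y\cdot D_y.$$

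Differentiate $Lu=-h$ twice in the direction $y$. Since $\mu$ and $\sigma$ are affine,

$$\mathcal A\big[A(x)(y,y)\big]=\rho A(x)(y,y)-D^2h(x)(y,y).$$

Suppose that $\inf_O(\lambda_{\min}(A)-\varepsilon\psi)=-\delta<0$. Since $A\ge0$ and $\psi\le0$ on $\partial O$, the infimum is attained at some $x_0\in O$. Let $e$ be a corresponding unit eigenvector. The function

$$Z(x,y)=A(x)(y,y)-(\varepsilon\psi(x)-\delta)|y|^2$$

is nonnegative and vanishes at $(x_0,e)$.

Since $A(x_0)(e,e)+\delta=\varepsilon\psi(x_0)$, both terms on the left are at most $C\varepsilon$. The bounds on $\psi$ now give $\mathcal AZ\le-c_0/2+C\varepsilon$ a.e. near $(x_0,e)$, with $C$ independent of $\varepsilon$. For small $\varepsilon$ this contradicts (F2). ∎

**Proof of Theorem 1(a).**

*Step 1: estimates near a tip $z$.* Let $\zeta\ge0$ be a smooth cutoff with small support, equal to $1$ near $z$. By (4.9) and (4.10), Lemma 8 applies to $\psi=\zeta w^{3/4}$. Hence, in $\Omega$ near $z$,

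$$b\cdot Dw=-A(b,b)\le-cw^{3/4}.$$

So $w^{1/4}$ decreases along the flow at a rate bounded below. For $x\in\Omega$ near $z$, the time $\tau(x)$ at which the flow reaches $E$ therefore satisfies

$$\tau(x)\le Cw(x)^{1/4}.\tag{5.1}$$

Let $y\in E$ and $x\in\Omega$ be near $z$. Put $t=\ell(y)$, which is small by upper semicontinuity. Then $\Phi_{-t}y\in E$. Since $\sqrt w$ and the flow are Lipschitz, $w(\Phi_{-t}x)\le C|x-y|^2$. Also $\tau(\Phi_{-t}x)>t$. Thus (5.1) and (3.3) give, near $z$,

$$\ell\le C\operatorname{dist}(\cdot,\Omega)^{1/2},\qquad g\le C\operatorname{dist}(\cdot,\Omega)^{1/2}.\tag{5.2}$$

*Step 2: every point of $\partial\Omega$ is a tip.* Suppose that $y\in\partial\Omega$ has $\ell(y)>0$, and put $z=\pi(y)$. By backward invariance of $\Omega$ and continuity of the flow, the segment $[z,y]$ lies in $\overline\Omega$. But $\ell(z+tb(z))=t$, which contradicts (5.2) for small $t>0$.

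It follows that $x=\pi(x)+\ell(x)b(\pi(x))$ is the unique representation claimed in (a).

The function $\ell$ is continuous. Indeed, it vanishes on $\overline\Omega$. If $x_k\to x$ in $E$ and $\ell(x_k)\to t$, then $x-tb(x)$ lies on $\partial\Omega$, and $Du$ takes the same value there as at $x$. This point is a tip, so $t=\ell(x)$. Hence $\pi$ is continuous too.

*Step 3: the Hessian on $\overline\Omega$.* By Step 2, (5.2) holds near every point of $\partial\Omega$. So (4.3) gives

$$\|A-A(x)\|_{x,r}\le Cr^{1/2},$$

locally uniformly for $x\in\overline\Omega$. Comparing overlapping balls shows that $A\in C^{1/2}_{\rm loc}(\overline\Omega)$. By Morrey's inequality, $Du$ is differentiable at each $x\in\overline\Omega$, with derivative $A(x)$.

*Step 4: the Hessian on $E$.* Fix $z\in\partial\Omega$, and let $r=|y-z|$ be small. By (5.1), the forward trajectory from $y$ spends time at most $Cr^{1/2}$ in $\Omega$. During that time $w$ decreases, so

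$$\Big|\frac d{ds}Du(\Phi_sy)\Big|=|Dw(\Phi_sy)|\le Cw(y)^{1/2}\le Cr.$$

Afterwards $Du$ is constant along the trajectory. For fixed $t\ge0$, therefore,

$$Du(\Phi_ty)=Du(y)+O(r^{3/2}),\qquad\Phi_ty=y+tb(y)+O(r^{3/2}).$$

If $Du$ is differentiable at $x=z+tb(z)$, the chain rule gives $A(x)(I+tQA(z))=A(z)$. Consequently,

$$A(x)=A(\pi x)\big(I+\ell(x)Q(x)A(\pi x)\big)^{-1}\quad\text{for a.e. }x\in\mathbb R^n.\tag{5.3}$$

The right side is continuous, so $u\in C^2(\mathbb R^n)$. ∎

In particular $F$ and $g$ are continuous, and (5.3) holds everywhere.

## 6. Nondegeneracy

In this section and the next, $h\in C^2$.

**Proposition 9.** *$F>0$ on $\partial\Omega$.*

*Proof.* By (4.9), $F\ge0$ on $\partial\Omega$. Suppose that $F$ vanishes at a boundary point, which we take to be $0$. In the next two paragraphs, $O(\cdot)$ refers to $L^s$-means on $B_r$, for every finite $s$. We use the identity

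$$a(0):A=g+\rho u-\mu\cdot Du-h-(a-a(0)):A.\tag{6.1}$$

By (5.2) and (F1), $A-A(0)=O(r^{1/2})$, and so $F=O(r^{1/2})$. The bound $g\le CF^2$ gives $g=O(r)$. Now (F1) with $\gamma=3/4$ gives $A-A(0)=O(r^{3/4})$. Hence $F=O(r^{3/4})$ and $g=O(r^{3/2})$.

The right side of (6.1) is therefore an affine function plus $O(r^{3/2})$. By (F1), there is a polynomial $P$ of degree at most three with

$$D^j(u-P)=O(r^{7/2-j}),\qquad j=0,1,2.\tag{6.2}$$

The function $y\mapsto\mathcal F(y,DP(y),D^2P(y))$ is $C^1$ and vanishes at $0$. Let $F_1$ be its differential at $0$. By (6.2),

$$F(ry)/r\longrightarrow F_1(y)\quad\text{in }L^q_{\rm loc}(\mathbb R^n).\tag{6.3}$$

Since $w\ge0$ and $w(0)=0$, Harnack's inequality and (3.2) give

$$\sup_{B_r}w\le Cr^2\|F\|_{0,2r}\le Cr^3.\tag{6.4}$$

We claim that $F_1\ne0$. By (6.2) and (6.4), the smooth function $H(DP)$ is $O(r^{5/2})$ in mean on $B_r$. So its first and second derivatives vanish at $0$. With $A,b,Q$ evaluated at $0$, this says

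$$Ab=0,\qquad\partial_bD^2P=-AQA.$$

Thus the curve $t\mapsto(tb,DP(tb),D^2P(tb))$ agrees to first order at $t=0$ with the curve $(tb,Du(0),A_t)$ of Lemma 4. It follows that $F_1(b)=G''(0)\ge c_0|b|^2>0$.

By (3.2), (6.3) and (6.4), a subsequence of $w(ry)/r^3$ converges weakly in $W^{2,q}_{\rm loc}$ to a function $U$ with

$$0\le U\le C|y|^3,\qquad a(0):D^2U\le F_1.$$

In the half-space $\{F_1<0\}$, $U$ is a nonnegative strict supersolution, so it is positive there. Hopf's lemma at the origin forces $U$ to grow at least linearly along the inner normal. This contradicts $U\le C|y|^3$. ∎

## 7. The free boundary

Fix $z\in\partial\Omega$. All statements in this section are local near $z$, where now $F\ge c>0$. For $x\in\Omega$ write $d(x)=\operatorname{dist}(x,\partial\Omega)$. By (4.9), $w\le Cd^2$.

Solve $Lu_0=-h$ in a ball around $z$, and put $v=u-u_0$. Then $u_0\in C^{j+2,\beta}$ whenever $h\in C^{j,\beta}$, and $Lv=0$ in $\Omega$.

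If $v\in C^{m,\beta}(\overline\Omega)$ with $m\ge2$ and $0<\beta<1$, then

$$|D^{m+i}v|\le C_i\,d^{\beta-i}\qquad(i\ge1).\tag{7.1}$$

Indeed, let $P$ be the Taylor polynomial of $v$ of degree $m$ at $x$. Then $|v-P|\le Cd^{m+\beta}$ on $B_{d}(x)$, where $d=d(x)$. Also $L(v-P)=-LP$ is a polynomial with bounded coefficients that is $O(|y-x|^{m-1})$. Rescaled interior estimates give (7.1).

**Proposition 10.** *Near $z$, the set $\Omega$ has $C^{1,\beta}$ boundary for some $\beta>0$, and $b\cdot\nu>0$.*

*Proof.* We know that $A,F\in C^{1/2}(\overline\Omega)$. By (7.1) with $m=2$,

$$|DF|\le Cd^{-1/2}\le Cw^{-1/4}\quad\text{in }\Omega.$$

Interior Schauder estimates for $L_0w=F$, together with $w\le Cd^2$, give $|D^2w|\le C$ in $\Omega$. Differentiating this equation in a unit direction $e$ gives $a:D^2w_e\ge-Cw^{-1/4}$.

By (4.10) and $F\ge c$, the quantity $a:D^2(w_e+Mw^{3/4})$ is bounded below if $M$ is large. The function $w_e+Mw^{3/4}$ has bounded gradient and vanishes on $\partial\Omega$. Multiply it by a cutoff and apply Lemma 8. Letting $e$ run through the positive and negative coordinate directions, we obtain $A\ge c|Dw|I$. Hence

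$$b\cdot Dw=-A(b,b)\le-c|Dw|.$$

So, near $z$, $w$ is nonincreasing in every direction of an open cone around $b(z)$. It follows that $\Omega$ is a Lipschitz subgraph in the direction $b(z)$. Moreover, $E$ contains a truncated open cone with vertex $z$ and axis $b(z)$.

We can write (3.2) as

$$\operatorname{div}(aDw)=f\mathbf 1_\Omega,\qquad f=F+(\operatorname{div}a-\mu)\cdot Dw.\tag{7.2}$$

The restriction of $f$ to $\overline\Omega$ extends to a positive Hölder function near $z$. Every blow-up of $w$ at $z$ vanishes on an open cone, so it is not a nonzero polynomial. By (F4), $\partial\Omega$ is $C^{1,\beta}$ near $z$. The cone gives $b\cdot\nu>0$. ∎

Since $F$ depends on $D^2u$, higher regularity requires an extra derivative of $u$. Transversality provides it.

**Lemma 11.** *Let $j\ge1$ and $0<\beta<1$. If $\partial\Omega\in C^{j,\beta}$, $h\in C^{j,\beta}$ and $u\in C^{j+1,\beta}(\overline\Omega)$, then $u\in C^{j+2,\beta}(\overline\Omega)$.*

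*Proof.* Put $m=j+1$. Each derivative $w_e$ vanishes on $\partial\Omega$ and solves

$$\operatorname{div}(aDw_e)=\operatorname{div}\big(fe-(\partial_ea)Dw\big)\quad\text{in }\Omega.$$

The vector field on the right is in $C^{j-1,\beta}(\overline\Omega)$. Boundary Schauder theory gives $w_e\in C^{j,\beta}(\overline\Omega)$; for $j=1$ see [GT, §8.11]. So $w\in C^{m,\beta}(\overline\Omega)$.

Differentiating $w=-H(Du)$ $m$ times shows that $(b\cdot D)D^mu\in C^\beta(\overline\Omega)$. Since $u_0\in C^{m+1,\beta}$, we also have

$$(b\cdot D)D^mv\in C^\beta(\overline\Omega).\tag{7.3}$$

Fix $x\in\Omega$ and put $d=d(x)$. Let $\varphi=(b(x)\cdot D)D^mv$, with the vector $b(x)$ frozen. By (7.1), (7.3) and the Lipschitz continuity of $b$, the oscillation of $\varphi$ on $B_{d/2}(x)$ is at most $Cd^\beta$.

Differentiating $Lv=0$ expresses $a:D^2\varphi$ through derivatives of $v$ of order at most $m+2$. By (7.1), on this ball $a:D^2\varphi$ is $O(d^{\beta-2})$ and its gradient is $O(d^{\beta-3})$. Interior estimates give $|D^2\varphi(x)|\le Cd^{\beta-2}$. That is,

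$$|(b\cdot D)D^{m+2}v|\le Cd^{\beta-2}.$$

By transversality, $d(\Phi_{-t}x)\ge c(d(x)+t)$ for $0\le t\le t_0$, with $t_0>0$ fixed. Integrating along this trajectory gives

$$|D^{m+2}v(x)|\le C+C\int_0^{t_0}(d(x)+t)^{\beta-2}dt\le Cd(x)^{\beta-1}.$$

In a Lipschitz domain, this gradient bound implies $D^{m+1}v\in C^\beta(\overline\Omega)$. ∎

**Proof of Theorem 1(b).** Proposition 10 gives the statements about $\partial\Omega$. Take $\beta\le\frac12$ there. Lemma 11 with $j=1$ gives $A\in C^1(\overline\Omega)$.

By (a), the $C^1$ map $(z,t)\mapsto z+tb(z)$ is a homeomorphism from $\partial\Omega\times[0,\infty)$ onto $E$, with inverse $(\pi,\ell)$. Since $Ab=0$ on $\partial\Omega$, its differential is

$$(e,s)\longmapsto(I+tQA(z))(e+sb(z)),\qquad e\in T_z\partial\Omega.$$

This is invertible by transversality. So $\pi$ and $\ell$ are $C^1$ on $E$ up to the boundary, and by (5.3) so is $A$. Thus $A$ is continuous, and is $C^1$ up to the boundary on each side of a $C^1$ hypersurface. It is therefore locally Lipschitz.

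Finally, $g=0$ in $\Omega$. By (5.3) and Lemma 4, the right derivative of $t\mapsto g(z+tb(z))$ at $0$ equals $F(z)>0$. So $g$ is not $C^1$ near $z$, and $u$ is not $C^3$ near $z$. ∎

**Proof of Theorem 1(c).** Suppose the hypotheses of Lemma 11 hold for $(j,\beta)$, and that $h\in C^{j+1,\beta}$. Then $u\in C^{j+2,\beta}(\overline\Omega)$, so $w\in C^2(\overline\Omega)$ and $F\in C^{j,\beta}(\overline\Omega)$. By (F5), $\partial\Omega\in C^{j+1,\beta}$. The hypotheses of Lemma 11 therefore hold for $(j+1,\beta)$.

Start with $j=1$ and a small $\beta\le\alpha$. After one step the hypotheses hold for $(2,\beta)$, and hence for $(1,\alpha)$. Iterate with exponent $\alpha$ up to $j=k$, and apply Lemma 11 once more. ∎

## 8. Proof of Theorem 2

Write $(\mathcal L\phi)_i=L_i\phi_i+\sum_j\lambda_{ij}\phi_j$. Since $0$ is interior to $K$, we have $\kappa(v)\ge c|v|$.

**Step 1: a convex $C^{1,1}$ solution.** Let $V^k_i$ be the value when controls are restricted to $d\xi=v_t\,dt$ with $\kappa(v_t)\le k$. This is a classical control problem, with compact convex control set $\{(v,s):\kappa(v)\le s\le k\}$ and control cost $s$.

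The state is affine in $(x,\xi)$, so $V^k_i$ is convex. The zero control gives $0\le V_i^k\le C(1+|x|^2)$.

For a fixed control, changing $x$ to $x\pm e$ changes $X$ by $\pm Z^e$. Here $Z^e$ is linear in $e$ and does not depend on the control. The moment assumption gives $\mathbb E\int_0^\infty e^{-\rho t}|Z^e_t|^2dt\le C|e|^2$. Hence

$$J_i(x+e,\xi)+J_i(x-e,\xi)\le2J_i(x,\xi)+C|e|^2.$$

It follows that $0\le D^2V_i^k\le CI$, uniformly in $k$.

By classical dynamic programming [FS], applied up to the first jump of $Y$, the functions $V^k_i$ are viscosity solutions of

$$(\mathcal LV^k)_i+h_i=k\,\big(|DV^k_i|_K-1\big)^+,\tag{8.1}$$

where $|\cdot|_K$ is the Minkowski gauge of $K$. Being $C^{1,1}$, they satisfy (8.1) a.e.

As $k\to\infty$, $V_i^k$ decreases to a function $u_i\ge V_i$ with $0\le D^2u_i\le CI$. The convergence holds in $C^1_{\rm loc}$, and the Hessians converge weak-$*$.

The left side of (8.1) is nonnegative and locally bounded uniformly in $k$. So $Du_i\in K$ and $(\mathcal Lu)_i+h_i\ge0$. On compact subsets of $\{H(Du_i)<0\}$, the right side vanishes for large $k$. Hence $u$ solves (1.2) a.e. Until we have shown $u=V$, the symbols $\Omega_i,b_i,\pi_i$ refer to $u_i$.

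**Step 2: regularity.** Each $u_i$ solves (1.1) with discount rate $\rho-\lambda_{ii}$ and running cost

$$\tilde h_i=h_i+\sum_{j\ne i}\lambda_{ij}u_j.$$

This cost is $C^{1,1}$ and satisfies $D^2\tilde h_i\ge c_0I$. Since $u_i$ is bounded below, $\inf|Du_i|=0$, so $\Omega_i\ne\emptyset$.

Theorem 1(a) gives $u_i\in C^2$ for all $i$. Then $\tilde h_i\in C^2$, and (b) gives $u_i\in C^{2,1}_{\rm loc}$ and transversality. Then $\tilde h_i\in C^{2,\alpha}_{\rm loc}$, and (c) gives $\partial\Omega_i\in C^{2,\alpha}$ and $b_i\in C^{3,\alpha}_{\rm loc}(\overline\Omega_i)$.

**Step 3: $u\le V$.** Let $J_i(x,\xi)<\infty$. Strong convexity of the $h_j$ gives $\mathbb E\int_0^\infty e^{-\rho t}|X_t|^2dt<\infty$.

Take a smooth, concave, nondecreasing $\chi$ with $\chi(s)=s$ for $s\le1$ and $\chi$ constant for $s\ge2$. Put $u^R_i=R\chi(u_i/R)$. These functions are bounded and $C^2$, and $Du_i^R\in K$. From $u_i\ge0$ and $D^2u_i\le CI$ we get $|Du_i|^2\le Cu_i$. Hence $|\mathcal Lu^R|\le C(1+|x|^2)$, uniformly in $R$.

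Because $Du_i^R\in K$, any displacement by the control lowers $u_i^R$ by at most its cost. Itô's formula and localization therefore give

$$u_i^R(x)\le\mathbb E\int_{[0,\infty)}e^{-\rho t}\big(-(\mathcal Lu^R)_{Y_t}(X_t)\,dt+\kappa(d\xi_t)\big).$$

Let $R\to\infty$ by dominated convergence, and use $-\mathcal Lu\le h$. We obtain $u_i(x)\le J_i(x,\xi)$. Thus $u=V$, which proves (i) and (ii).

**Step 4: the optimal control.** Consider an SDE with Lipschitz coefficients in a bounded $C^2$ domain, reflected along a $C^2$ field that points strictly inward. It has a unique strong solution, which is continuous [DI]; see also [LS]. By Step 2 and localization, this applies to $\Omega_i$ and the field $-b_i$, up to the exit from any compact set.

At time $0$ and at each jump of $Y$, move the state to $\pi_{Y_t}(X_{t-})$. Between these times, run the reflected diffusion of the current regime. This defines $(X,\xi^*)$ up to $T_\infty=\lim_{R\to\infty}T_R$, where $T_R=\inf\{t:|X_t|\ge R\}$.

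Three identities hold along this process:

* $(\mathcal Lu)_i+h_i=0$ on $\overline\Omega_i$, by continuity.
* $\kappa(b_i)=Du_i\cdot b_i$ on $\partial\Omega_i$, since $b_i$ is an outer normal to $K$ at $Du_i$.
* $u_i(y)-u_i(\pi_iy)=\kappa(y-\pi_iy)$, by (3.1).

For $\tau=T_R\wedge T$, Itô's formula thus gives

$$u_i(x)=\mathbb E\big[e^{-\rho\tau}u_{Y_\tau}(X_\tau)\big]+\mathbb E\int_{[0,\tau]}e^{-\rho t}\big(h_{Y_t}(X_t)\,dt+\kappa(d\xi^*_t)\big).\tag{8.2}$$

Since $u,h\ge0$ and $\kappa(v)\ge c|v|$, the variation of $\xi^*$ on $[0,T_\infty\wedge T)$ is a.s. finite. An affine SDE forced by a process of finite variation does not explode. Hence $T_\infty=\infty$ a.s.

Drop the first term on the right of (8.2), and let $R,T\to\infty$. This gives $J_i(x,\xi^*)\le u_i(x)=V_i(x)$, so $\xi^*$ is optimal.

**Step 5: uniqueness.** The average of two optimal controls produces the average of their state processes. Since $\kappa$ is sublinear and each $h_i$ is strictly convex, the two states agree $dt\otimes d\mathbb P$-a.e. By right-continuity they are indistinguishable. The state equation then shows that the two controls coincide. This proves (iii). ∎
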